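# On quasi-stationary distributions for population processes with strange attractors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study multitype birth-and-death processes with a scaling parameter $K$ whose limiting differential equation has an arbitrary attractor inside the positive orthant. A strange attractor carries uncountably many invariant measures, and we ask which of them the quasi-stationary distribution (qsd) selects as $K\to\infty$. For three species we prove, with no hyperbolicity assumption, that the limiting Lyapunov exponent of the process is at most the entropy of the Sinai–Ruelle–Bowen (SRB) part of the limit of the qsd. Thus chaos that persists in large populations comes from a physical measure of the differential equation, and the limit charges that measure. For a class of attractors containing the Lorenz attractor, the SRB measure is the only one selected, and it governs time averages from time $\log K$ up to exponentially long times. For the stochastic Ricker model and almost every growth rate without a stable cycle, the total variation distance between the qsd and the discretized invariant density is $K^{-1/4+o(1)}$.

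**Keywords:** Markov jump process, population ecology, demographic noise, SRB measure, Lorenz attractor, Ricker model.

## 1 Introduction

A finite population eventually dies out, but it may first spend a very long time in a statistical equilibrium. This equilibrium is what a field ecologist observes, and it is described by a quasi-stationary distribution. When the population size is of order $K$, the densities follow a differential equation over bounded time intervals. One would like to read the qsd off that equation.

Chazottes, Collet and Méléard [CCM19] treated multitype birth-and-death processes whose equation has one attracting fixed point. They showed that the qsd is reached in a time of order $\log K$ and lasts for a time exponential in $K$. They point out that population equations can also have strange attractors, and leave this case aside. There the first problem is to identify the limit of the qsd. The process and the deterministic orbit separate after a time of order $\log K$, so the law of large numbers only shows that the limit is invariant. Freidlin–Wentzell estimates do not help, since all the invariant measures of a transitive attractor have the same cost.

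We prove three results on this problem.

- Theorem 3.1 assumes nothing about the dynamics on the attractor. For three species, if the Lyapunov exponent computed along the process stays positive as $K\to\infty$, then the limit of the qsd has an SRB component, with an explicit lower bound on its entropy. Whether noise can create chaos has been debated in ecology [RW, DDCHC]. For three species and vanishing demographic noise, it cannot.
- Theorem 3.2 identifies the limit on attractors with a dominated splitting and a unique candidate measure, in particular on the Lorenz attractor. It also shows that $\log K$ remains the relaxation scale for time averages.
- Theorem 3.3 concerns the Ricker model, the standard chaotic model with discrete generations. It gives convergence of the qsd in total variation, with the exact exponent.

Let us compare with earlier work. The refinements of [CCM19] known to us, such as [BBL, CMM], concern equilibria. For the Ricker model and other interval maps, the limit of the qsd was studied in [Hö, KLZ, RZ] and identified in the presence of a stable cycle. For general dynamics, [FS, Ma, BFW] give conditions under which the limit is invariant and carried by attractors; see also the survey [Sc]. They do not determine the limit on a chaotic attractor.

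For diffusions and random maps the corresponding property is called stochastic stability. It is known for hyperbolic attractors and a Lorenz-type model [Ki], for sectional-Anosov flows [MM], and, with bounded noise, for non-uniformly expanding interval maps [BaV, Sh] and Hénon-like maps [BeV]. Cowieson and Young [CY] showed that zero-noise limits of $C^\infty$ systems satisfy Pesin's formula if the Lyapunov exponents pass to the limit. Theorem 3.1 needs no such continuity. It is a stochastic counterpart of the existence theorems for SRB measures on surfaces of Burguet [Bu] and of Buzzi, Crovisier and Sarig [BCS], and we use Burguet's form of Yomdin's method. As far as we know, Theorem 3.1 and the exponent in Theorem 3.3 are new even for Gaussian noise.

Sections 2 and 3 contain the hypotheses and the statements. In Section 4 we localize the qsd and couple the process with a Gaussian chain. The three theorems are proved in Sections 5, 6 and 7.

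## 2 Setting and standing assumptions

We write $\mathcal O=(0,\infty)^d$, $|x|$ for the $\ell^1$ norm and $\|x\|$ for the Euclidean norm. The constants $C,c>0$ do not depend on $K$, which is always taken large.

### 2.1 A class of vector fields

Let $\Phi_t$ be the flow of $F=B-D$, and let $f=\Phi_1$. An *attractor* is a nonempty compact invariant set which uniformly attracts one of its neighborhoods. We assume the following.

- **(H1)** $B_j(x)=x_jb_j(x)$ and $D_j(x)=x_jd_j(x)$, where $b_j,d_j$ are positive and $C^\infty$ on $\mathbb R_+^d$.
- **(H2)** There are $R,c_0>0$ such that $\sum_jD_j(x)\ge2\sum_jB_j(x)+c_0|x|^2$ for $|x|\ge R$.
- **(H3)** There is an attractor $\mathcal A\subset\mathcal O$ whose basin is $\mathcal O$.

Hypothesis (H3) says that the species coexist deterministically. The set $\mathcal A$ may contain any number of smaller attractors.

### 2.2 An example

Along the Lorenz field $(10(y-x),\,28x-y-xz,\,xy-\frac83z)$, the distance to $(0,0,38)$ decreases outside a ball. Translate this point to a point $o$ deep inside $\mathcal O$. Outside the ball, interpolate with the field $(x_j(o_j-x_j))_j$, which also decreases the distance to $o$. Call the result $F$, take for $b_j$ a large constant, and put $d_j=b_j-F_j/x_j$. Then (H1)–(H3) hold, and $\mathcal A$ contains the Lorenz attractor.

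### 2.3 The stochastic process and its basic properties

The process $X_t$ lives on $K^{-1}\mathbb Z_+^d$. Its $j$th coordinate increases by $1/K$ at rate $KB_j(X_t)$ and decreases by $1/K$ at rate $KD_j(X_t)$. Let $T$ be the first time a coordinate vanishes. A qsd is a probability measure $\mathfrak m_K$ on the lattice points of $\mathcal O$ such that, for some $\lambda_0=\lambda_0(K)$,
$$\mathbb P_{\mathfrak m_K}(X_t\in\cdot\,,\ T>t)=e^{-\lambda_0t}\,\mathfrak m_K,\qquad t\ge0.\tag{2.1}$$
Under (H1) and (H2) a qsd exists [CV]. We fix one for each $K$. By irreducibility it has full support.

We use two standard finite-time estimates [SW, Chapter 5], both uniform for $x$ in a compact subset of $\mathcal O$. For fixed $t,\varepsilon>0$,
$$\mathbb P_x\Big(\sup_{s\le t}\|X_s-\Phi_sx\|>\varepsilon\Big)\le e^{-cK}.\tag{2.2}$$
For every $\alpha>0$ there is $\varepsilon>0$ such that, for any fixed ball $\mathcal B$,
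$$\mathbb P_x(X_1\in\mathcal B)\ge e^{-\alpha K}\quad\text{if } f(x)\text{ is within }\varepsilon\text{ of the center of }\mathcal B.\tag{2.3}$$

### 2.4 SRB measures

Let $\eta$ be a finite flow-invariant measure on $\mathcal A$. We write $h(\eta)$ for its entropy under $f$, extended linearly from probability measures, and $\lambda^+(x)$ for the top Lyapunov exponent. Let $W^u(x)$ be the set of $y$ such that $\|f^{-n}x-f^{-n}y\|\to0$ exponentially. An *unstable curve* is an embedded $C^1$ arc contained in such a set. We recall the following facts [BP, LY].

- **(P1)** For $\eta$-almost every $x$, $W^u(x)$ is an immersed manifold whose dimension is the number of positive exponents. The measure $\eta$ is called *SRB* if $\lambda^+>0$ almost everywhere and its conditional measures on these manifolds are absolutely continuous.
- **(P2)** The entropy is at most the integral of the sum of the positive exponents. If $\lambda^+>0$ almost everywhere, equality holds exactly when $\eta$ is SRB.
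- **(P3)** Let $d=3$. An ergodic measure which is not carried by an equilibrium or a periodic orbit has at most one positive exponent. An ergodic SRB probability measure is *physical*: it describes the time averages of a set of initial conditions of positive volume.

We denote by $\eta^{\rm SRB}$ the part of the ergodic decomposition of $\eta$ which consists of SRB measures. By (P2), it dominates every SRB measure dominated by $\eta$.

## 3 Statements of the main results

Fix a compact neighborhood $V_0\subset\mathcal O$ of $\mathcal A$, and integers $t_K$ with $t_K/\log K\to\infty$. The Lyapunov exponent of a population time series is usually computed from the product of Jacobians
$$J_n=Df(X_{n-1})\cdots Df(X_0).$$
Accordingly, we set
$$\chi_K=\mathbb E_{\mathfrak m_K}\Big[\frac1{t_K}\log^+\|J_{t_K}\|\ ;\ X_0,\dots,X_{t_K}\in V_0\Big].$$
By Section 4.1, the event in this expectation has probability tending to one if $t_K\le e^{cK}$. Moreover $(\mathfrak m_K)$ is tight, and its limit points are invariant measures on $\mathcal A$.

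**Theorem 3.1.** *Assume (H1)–(H3), and suppose that $\mathfrak m_K\to\mu$ and $\chi_K\to\chi$ along a subsequence.*

*(i) If $\chi>0$, then $\mu$ dominates a nonzero mixture of measures which are carried by unstable curves and are absolutely continuous with respect to arc length.*

*(ii) If $d=3$, then*
$$\chi\le h(\mu^{\rm SRB}).$$

For three species, $\chi>0$ therefore forces $\mu$ to have a component which is a chaotic physical measure. If the equation has no SRB measure, then $\chi_K\to0$, however large its topological entropy.

For the second result, let $\Lambda\subset\mathcal O$ be an attractor. A continuous invariant splitting $E\oplus G$ of the tangent bundle over $\Lambda$ is *dominated* if $\|D\Phi_t|E\|\,\|(D\Phi_t|G)^{-1}\|\le1/2$ on $\Lambda$ for some $t>0$. Put $\psi=\log|\det Df|_G|$ and consider the following condition.

- **(H4)** $\Lambda$ has a dominated splitting, and there is a probability measure $\mu_\Lambda$ such that every invariant probability measure $\eta$ on $\Lambda$ with $h(\eta)\ge\int\psi\,d\eta$ equals $\mu_\Lambda$.

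A transitive attractor in dimension three is *singular hyperbolic* if its equilibria are hyperbolic and it has a dominated splitting with $E$ a uniformly contracted line and with area uniformly expanded in $G$. The Lorenz attractor is of this type [Tu]. Such an attractor carries a unique physical measure [APPV].

**Theorem 3.2.** *Assume (H1)–(H4).*

*(i) Let $W$ be a compact subset of the basin of $\Lambda$. There is $c>0$ such that, if $t_K/\log K\to\infty$ and $t_K\le e^{cK}$, then for every bounded continuous $\varphi$,*
$$\frac1{t_K}\int_0^{t_K}\varphi(X_s)\,ds\longrightarrow\int\varphi\,d\mu_\Lambda$$
*in probability, uniformly over initial states in $W$.*

*(ii) Every limit point $\mu$ of $(\mathfrak m_K)$ satisfies $\mu|_\Lambda=\mu(\Lambda)\mu_\Lambda$. If the basin of $\Lambda$ is dense in $\mathcal O$, then $\mathfrak m_K\to\mu_\Lambda$.*

*Every singular hyperbolic attractor satisfies (H4), with $\mu_\Lambda$ its physical measure.*

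The third result is in discrete time. Let $g(x)=xe^{a-x}$ with $a>0$. In the stochastic Ricker model, $KX_{n+1}$ is Poisson with mean $Kg(X_n)$, given the past. This chain has a qsd on $K^{-1}\{1,2,\dots\}$ [FS], again denoted by $\mathfrak m_K$.

The map $g$ has negative Schwarzian derivative and one critical point, $x=1$. Call $a$ *chaotic* if the orbit of $1$ is infinite and $|(g^n)'(g(1))|$ grows exponentially (the Collet–Eckmann condition). By the theorems on nontrivial analytic unimodal families [ALM, AM], almost every $a$ either is chaotic or gives a hyperbolic attracting cycle. For chaotic $a$, the map $g$ has a unique invariant probability density $\rho$. Put $\rho_K(n/K)=\int_{n/K}^{(n+1)/K}\rho$.

**Theorem 3.3.** *Let $a$ be chaotic. There is $c>0$ such that, for every $\varepsilon>0$ and all large $K$,*
$$cK^{-1/4}\le\|\mathfrak m_K-\rho_K\|_{\rm TV}\le K^{-1/4+\varepsilon}.$$
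*Moreover, with $t=\lceil K^\varepsilon\rceil$ and uniformly for $x$ in a neighborhood of the support of $\rho$,*
$$\Big\|\frac1t\sum_{n=1}^t\mathbb P_x(X_n\in\cdot)-\mathfrak m_K\Big\|_{\rm TV}\longrightarrow0.$$

Together with the known case of a stable cycle, this determines the limit of the qsd for almost every growth rate.

**Remark 3.1.** Theorem 3.1 does not assert that $\chi>0$ on a given attractor. We do not prove convergence of the qsd on Hénon-like attractors, nor relaxation in total variation for flows.

## 4 Some preparatory results

### 4.1 Concentration of the qsd

**Lemma 4.1.** *Let $V$ be a neighborhood of an attractor $\Lambda\subset\mathcal O$, and $W$ a compact subset of its basin. There are $t_0,c>0$ such that, from any $x\in W$ and with probability at least $1-e^{-cK}$, $X_t\in V$ for all $t\in[t_0,e^{cK}]$. If $W$ is a small enough neighborhood of $\Lambda$, this holds on $[0,e^{cK}]$.*

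*Proof.* Take a compact neighborhood $V'$ of $\Lambda$ in the basin whose forward orbit stays at positive distance from $V^c$. Take $t_0$ with $\Phi_{t_0}(W\cup V')\subset\operatorname{int}V'$. Apply (2.2) on successive intervals of length $t_0$. ∎

The next lemma is in the spirit of [FS, Ma].

**Lemma 4.2.** *We have $\lambda_0\le e^{-cK}$. If $\Lambda$ is an attractor whose basin is dense in $\mathcal O$, for instance $\mathcal A$, then $\mathfrak m_K(V)\to1$ for every neighborhood $V$ of $\Lambda$. The limit points of $(\mathfrak m_K)$ are invariant.*

*Proof.* We may take $V$ compact and contained in the basin. Apply Lemma 4.1 with $W=V$, decreasing $c$ so that $c<1$. Evaluating (2.1) on $V$ gives $e^{-\lambda_0t_0}\ge1-e^{-cK}$, which is the first claim.

Suppose that, from each point of a set $W$, the process is absorbed or in $V$ at a fixed time $t\ge t_0$ with probability at least $e^{-cK/2}$. Evaluating (2.1) on $V^c$ gives
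$$e^{-\lambda_0t}\mathfrak m_K(V^c)\le e^{-cK}+\mathfrak m_K(V^c)-e^{-cK/2}\mathfrak m_K(W\setminus V).$$
Hence
$$\mathfrak m_K(W\setminus V)\le Ce^{-cK/2}.\tag{4.1}$$
We now consider three regions.

*Large states.* Let $\mathcal L_K$ be the generator. By concavity and (H2), $\mathcal L_K(-1/|x|)\le-c_0$ for $|x|\ge R$. The mean time to reach $\{|x|\le R\}$ is therefore uniformly bounded. Also $\mathcal L_K2^{K|x|}\le CK2^{KR}$. So, for $R'\ge R$, the probability of going from $|x|\le R'$ to $|x|\ge R'+1$ before time $K$ is at most $CK^22^{-K}$. Now (2.1) with $t=K$ gives $\mathfrak m_K(|x|\ge R+1)\le C/K$.

*States with $|x|\le R+1$ and some $x_j\le\theta$.* While $|X_t|\le R+2$, the per capita rates lie between two positive constants. Give each individual independent Poisson clocks. With a fixed probability $q>0$, its clocks force it to die childless before time $1$. Hence
$$\mathbb P_x(T\le1)\ge q^{\theta K}-CK^22^{-K},$$
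and (4.1) applies if $\theta$ is small.

*The remaining compact set $W\subset\mathcal O$.* Choose finitely many closed balls in the basin whose centers are sufficiently dense in $f(W)$. By (2.3) and Lemma 4.1, (4.1) applies to $W$.

Finally, invariance follows from (2.1), (2.2) and $\lambda_0\to0$. ∎

### 4.2 Coupling with a Gaussian chain

In Sections 5 and 6 the process stays in a compact subset of $\mathcal O$ with probability tending to one. We may thus modify the rates outside a larger compact set, so that they are smooth and positive on $\mathbb R^d$ and all equal to $1$ near infinity. Then $f$ is a diffeomorphism of $\mathbb R^d$ with bounded derivatives. The matrix
$$\Sigma(x)=\int_0^1D\Phi_{1-t}(\Phi_tx)\,\operatorname{diag}(B+D)(\Phi_tx)\,D\Phi_{1-t}(\Phi_tx)^{\mathsf T}dt$$
is smooth and uniformly positive definite, with bounded derivatives. With independent standard Gaussian vectors $Z_i$, define
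$$Y_{i+1}=f(Y_i)+K^{-1/2}\Sigma(Y_i)^{1/2}Z_{i+1}.\tag{4.2}$$
Let $\widetilde X_i=X_i+U_i/K$, where the $U_i$ are independent and uniform on $[-\frac12,\frac12]^d$.

**Lemma 4.3.** *If $\|Y_0-X_0\|\le d/K$, the two chains can be coupled so that $\widetilde X_i=Y_i$ for $1\le i\le n$ with probability at least $1-CnK^{-1/8}$.*

*Proof.* Since $X_i$ is recovered from $\widetilde X_i$ by rounding, it suffices to treat $n=1$. Let $X_0=x$ and $\tau=1/\lceil K^{1/4}\rceil$.

Let $X'$ be the process whose rates on $[k\tau,(k+1)\tau)$ are evaluated at $\Phi_{t-k\tau}(X'_{k\tau})$. On such an interval,
$$\mathbb E\|X_t-\Phi_{t-k\tau}X_{k\tau}\|^2\le C\tau/K.$$
Since $u\log(u/v)-u+v\le(u-v)^2/v$, the relative entropy of the law of $X$ with respect to that of $X'$ on $[0,1]$ is at most $C\tau$. By Pinsker's inequality their distance is at most $CK^{-1/8}$.

Given $X'_{k\tau}=x'$, the coordinates of $K(X'_{(k+1)\tau}-x')$ are independent differences of Poisson variables with means of order $K\tau$. By the local limit theorem, $X'_{(k+1)\tau}+U/K$ is within $C(K\tau)^{-1/2}$ in total variation of
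$$\mathcal N\big(\Phi_\tau x',K^{-1}S(x')\big),\qquad S=\int_0^\tau\operatorname{diag}(B+D)\circ\Phi_t\,dt.$$

Put $x_k=\Phi_{k\tau}x$, and consider the linear chain
$$y_0=x,\qquad y_{k+1}=x_{k+1}+D\Phi_\tau(x_k)(y_k-x_k)+K^{-1/2}S(x_k)^{1/2}Z'_k.$$
Except with probability $O(1/K)$, $\|y_k-x_k\|\le K^{-1/2}\log K$ for all $k\le1/\tau$. Suppose this holds and $y_k$ rounds to $x'$. Then the two Gaussian transition laws have means differing by $O(1/K)$, and covariances with relative difference $O(K^{-1/2}\log K)$. Their distance is again $O((K\tau)^{-1/2})$. Coupling step by step thus fails with probability $O(\tau^{-1}(K\tau)^{-1/2})=O(K^{-1/8})$.

Finally, $y_{1/\tau}$ is Gaussian with mean $f(x)$ and covariance $K^{-1}(\Sigma(x)+O(\tau))$. Its law is within $O(\tau)$ of that of $Y_1$. ∎

## 5 Proof of Theorem 3.1

### 5.1 Plan for the proof

We spread the initial state along a short segment and condition on the residuals $w_{i+1}=Y_{i+1}-f(Y_i)$. The segment is then transported by the maps $f+w_i$, whose derivatives are exactly those of $f$. We cut its images for two reasons: to keep them nearly straight, and to keep them short. Cuts of the first kind account for an arbitrarily small exponential rate. The exponent $\chi$ must therefore come from cuts of the second kind, and these produce unstable curves of macroscopic size.

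Let $L\ge2$ bound $\|Df\|$ and $\|Df^{-1}\|$.

### 5.2 Cutting curves

Fix $r\ge3$. Call a curve $\gamma:[0,1]\to\mathbb R^d$ *regular* if $\inf\|\gamma'\|>0$ and
$$\sup\|\gamma^{(j)}\|\le\inf\|\gamma'\|\qquad(2\le j\le r).$$
Its *size* is $\sup\|\gamma'\|$. A regular curve is embedded, and its speed varies by a factor at most $2$. Restrictions to subintervals are always reparametrized affinely by $[0,1]$. They are again regular.

The following is a simple form of the reparametrization lemma used in [Bu].

**Lemma 5.1.** *For each $p\ge1$ there is $\delta_0>0$ with the following property. Let $\hat f=(f+w_p)\circ\dots\circ(f+w_1)$, with arbitrary vectors $w_i$, and let $\gamma$ be regular of size at most $\delta_0$. Then $[0,1]$ can be cut into at most $C_r\,p\,L^{2p/(r-1)}$ intervals, on each of which $\hat f\circ\gamma$ is regular. The constant $C_r$ does not depend on $p$.*

*Proof.* Let $\ell$ be the size of $\gamma$, and $v=(\hat f\circ\gamma)'$. Then
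$$\tfrac12L^{-p}\ell\le\|v\|\le L^p\ell.$$
We have $v^{(r-1)}=D\hat f\,\gamma^{(r)}+O_{r,p}(\ell^2)$, so $\|v^{(r-1)}\|\le2L^p\ell$ if $\delta_0$ is small.

Cut $[0,1]$ into $\lceil(16L^{2p})^{1/(r-1)}\rceil$ equal intervals, of length $b$. On each of them, the Taylor polynomial $P$ of $v$ of degree $r-2$ satisfies
$$b^j\sup\|(v-P)^{(j)}\|\le2L^p\ell\,b^{r-1}\le\tfrac14\inf\|v\|\qquad(0\le j\le r-1).$$

The polynomial $\|P\|^2$ has at most $2r$ intervals of monotonicity, and $\|P\|$ varies by a factor at most $4L^{2p}$. We can therefore cut again, into at most $C_rp$ intervals $H$ on which $\|P\|$ varies by a factor at most $2$. Equivalence of norms on polynomials of bounded degree, together with the last display, gives
$$|H|^j\sup_H\|v^{(j)}\|\le C_r\inf_H\|v\|\qquad(1\le j\le r-1).$$
Cutting each $H$ into $\lceil C_r\rceil$ equal parts yields regular curves. ∎

Fix $\varepsilon\in(0,1)$. Choose $r$, and then any sufficiently large $p$, so that twice the bound of Lemma 5.1 is at most $e^{\varepsilon p}$. A number $\delta\le\min(\delta_0,1)$ will be fixed below. Put
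$$m=\lceil\varepsilon^{-1}\log K\rceil,\qquad n=mp.$$

### 5.3 From the lattice to a segment

Let $X_0$ have law $\mathfrak m_K$. Let $s$ be uniform on $[0,1]$ and $e$ uniform on the unit sphere, independent of each other and of $(X,U)$. Start (4.2) from $Y_0=X_0+se/K$. By Section 4, the law of $Y_i$ tends to $\mu$, uniformly in $i\le n$. Set
$$v_n=Df(Y_{n-1})\cdots Df(Y_0)\,e.$$

The norm of a long matrix product is unstable under small changes of the factors, so the next lemma needs an argument.

**Lemma 5.2.** $\chi_K\le n^{-1}\mathbb E\log^+\|v_n\|+o(1)$.

*Proof.* By submultiplicativity and (2.1), replacing $t_K$ by $n$ in the definition of $\chi_K$ decreases it by at most $O(n/t_K)=o(1)$.

Given $X$, define on the cube $[-\frac12,\frac12]^N$, where $N=d(n-1)$,
$$M(u)=Df(X_{n-1}+u_{n-1}/K)\cdots Df(X_1+u_1/K).$$
Its Taylor polynomial of degree $q$ at $0$ has error at most $C_q(n/K)^{q+1}L^n$. Since $n=O(\log K)$, this is at most $1$ for a suitable fixed $q$.

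The Brudnyi–Ganzburg inequality [BG] states that a polynomial $P$ of degree $q$ on the cube satisfies
$$\sup|P|\le(4N/|A|)^q\sup_A|P|$$
for every measurable subset $A$ of positive volume $|A|$. Apply it to the sublevel sets of the entry which is largest at $0$. With probability at least $1-1/n$, this gives
$$\log^+\|M(0)\|\le\log^+\|M(U)\|+O(\log n).$$

The vector $e$ is independent of $(X,U)$, and $Df(Y_0)=Df(X_0)+O(1/K)$. Hence $\|M(U)Df(Y_0)e\|\ge\|M(U)\|/n$ with probability tending to one. By Lemma 4.3 this vector equals $v_n$ with probability tending to one. The lemma follows, since $\|J_n\|\le L\|M(0)\|$ and $n^{-1}\log^+\|J_n\|\le\log L$. ∎

### 5.4 Conditioning on the residuals

Given $X_0$, $e$ and the residuals, define for $t\in[0,1]$
$$y_0(t)=X_0+te/K,\qquad y_{i+1}(t)=f(y_i(t))+w_{i+1}.$$
Thus $Y_i=y_i(s)$. We construct intervals $[0,1]=I_0\supset I_1\supset\dots\supset I_m$ containing $s$, such that $\gamma_k=y_{kp}|_{I_k}$ is regular of size at most $\delta$. Given $I_k$, we make two cuts.

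- **(a)** Cut $I_k$ according to Lemma 5.1, applied to the composition $\hat f_k$ of the next $p$ maps, and halve each interval. This gives at most $e^{\varepsilon p}$ intervals. Let $H_k$ be the one containing $s$.
- **(b)** Let $\ell$ be the size of $y_{(k+1)p}|_{H_k}$. Cut $H_k$ into $N_k=\lceil\ell/\delta\rceil$ equal parts. Let $I_{k+1}$ be the one containing $s$.

The cuts are chosen measurably, and depend on $s$ only through the current interval.

Call step $k$ *large* if $N_k>1$. In that case $\gamma_{k+1}$ has size in $[\delta/4,\delta]$. Comparing speeds at the point $s$ gives $\ell\le\delta\|D\hat f_k(Y_{kp})\|$, so
$$N_k\le2\|D\hat f_k(Y_{kp})\|\quad\text{at a large step}.\tag{5.1}$$

The speed of $\gamma_m$ at the point $s$ is $|I_m|\,\|v_n\|/K$, and it is at most $1$. Therefore
$$\log^+\|v_n\|\le\log K+\sum_{k<m}\log\frac{|I_k|}{|H_k|}+\sum_{k<m}\log N_k.\tag{5.2}$$

Let $\mathcal G_k$ be generated by $X_0$, $e$, $w_1,\dots,w_{(k+1)p}$ and $I_k$. Let $\phi(y,\cdot)$ be the density of $\mathcal N(0,\Sigma(y)/K)$. Given $\mathcal G_k$, the density of $s$ on $I_k$ is proportional to
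$$t\longmapsto\prod_{i<(k+1)p}\phi(y_i(t),w_{i+1}).$$
We have $\|\nabla_y\log\phi(y,w)\|\le C(1+K\|w\|^2)$. Because of the halving in (a), the set $y_i(I_k)$ has diameter at most $L^p2^{\lfloor i/p\rfloor-k}\delta$ for $i<(k+1)p$. So the logarithm of the conditional density oscillates by at most
$$\Delta_k=CL^p\delta\sum_{i<(k+1)p}2^{\lfloor i/p\rfloor-k}\big(1+K\|w_{i+1}\|^2\big).$$
Since $K\,\mathbb E\|w_i\|^2\le C$, we can fix $\delta$, independently of $K$, so that $\mathbb E\Delta_k\le\varepsilon$ for all $k$.

The conditional probability $\pi(H)$ of an interval $H$ produced in (a) is at most $e^{\Delta_k}|H|/|I_k|$. Hence
$$\mathbb E\Big[\log\frac{|I_k|}{|H_k|}\,\Big|\,\mathcal G_k\Big]\le\Delta_k-\sum_H\pi(H)\log\pi(H)\le\Delta_k+\varepsilon p.$$

Let $A_k$ be the event that step $k$ is large and $\Delta_k\le1$. Since $\mathbb P(\Delta_k>1)\le\varepsilon$, Lemma 5.2, (5.1) and (5.2) give
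$$\chi_K\le(3+\log2L)\,\varepsilon+\frac1{mp}\sum_{k<m}\mathbb E\big[\log^+\big(2\|D\hat f_k(Y_{kp})\|\big);A_k\big]+o(1).\tag{5.3}$$

### 5.5 Passing to the limit

Write $Y_{(k+1)p}=\gamma_{k+1}(s_{k+1})$, and define a measure on pairs (curve, parameter) by
$$\hat\nu_K=\frac1m\sum_{k<m}\mathbb P\big((\gamma_{k+1},s_{k+1})\in\cdot\ ;A_k\big).$$
The event $A_k$ is determined by $\mathcal G_k$ and $I_{k+1}$. On it, the conditional density of $s_{k+1}$ is at most $e^{\Delta_k}\le3$. Thus $\hat\nu_K$ is at most three times the product of its first marginal with Lebesgue measure.

Regular curves of size in $[\delta/4,\delta]$ which meet a fixed compact set are relatively compact in $C^1$, and their limits are embedded arcs. Let $\hat\nu$ be a limit point of $(\hat\nu_K)$, and let $\nu$ be its image under $(\gamma,t)\mapsto\gamma(t)$. These measures have three properties.

1. The product bound persists, so $\nu$ is a mixture of absolutely continuous measures on curves.
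2. We have $\nu\le\mu$, because the laws of the $Y_i$ tend to $\mu$.
3. Almost every curve is unstable. Indeed, $y_{(k-j)p}(I_k)$ has diameter at most $2^{-j}\delta$. The residuals tend to $0$ and $m\to\infty$, so in the limit $\operatorname{diam}f^{-jp}\gamma\le2^{-j}\delta$ for all $j$.

Letting $K\to\infty$ in (5.3), we get
$$\chi\le(3+\log2L)\,\varepsilon+\frac1p\int\log^+\big(2\|Df^p(f^{-p}y)\|\big)\,d\nu(y).\tag{5.4}$$
If $\chi>0$ and $\varepsilon$ is small, then $\nu\ne0$. This proves (i).

### 5.6 Three species

Let $d=3$. An unstable curve contains at most one point which is fixed or periodic for the flow, since two such points cannot be backward asymptotic. So $\nu$ gives no mass to these points. By (P1), (P3) and $\nu\le\mu$, the measure $\nu$ is carried by the invariant set $\Omega$ on which $W^u$ has dimension one.

Call a Borel subset of $\Omega$ *thin* if it meets every unstable manifold in a set of zero length. Thin sets are stable under countable unions and under the flow. Choose a thin set $Z$ of maximal $\mu$-measure. By maximality, $Z$ is invariant modulo $\mu$, and $\mu|_{\Omega\setminus Z}$ vanishes on all thin sets.

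The measure $\mu|_{\Omega\setminus Z}$ is SRB. Otherwise the singular parts of its conditional measures, for a measurable partition subordinate to $W^u$, would charge a thin set. Here we use that a leaf contains only countably many atoms of positive length.

By properties 1 and 3, $\nu(Z)=0$. Hence
$$\nu\le\mu|_{\Omega\setminus Z}\le\mu^{\rm SRB}.$$
We may thus replace $\nu$ by $\mu^{\rm SRB}$ in (5.4). Letting $p\to\infty$ and then $\varepsilon\to0$, we obtain
$$\chi\le\int\lambda^+\,d\mu^{\rm SRB}=h(\mu^{\rm SRB}),$$
by the subadditive ergodic theorem, (P2) and (P3). ∎

## 6 Proof of Theorem 3.2

We apply to the chain (4.2) a volume argument known for deterministic systems; see [CYZ] and the references there.

### 6.1 Time averages

Changing the time unit, we may assume that domination holds with $t=1$. Extend $E$, $G$ and $\psi$ continuously to a small compact neighborhood $V$ of $\Lambda$. Define the cones
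$$\mathcal C(y)=\{u+v:\ u\in E_y,\ v\in G_y,\ \|u\|\le\|v\|\}.$$

By Lemma 4.1 and the Markov property, we can cut $[0,t_K]$ into blocks. It is therefore enough to treat an integer time $n$ with $\log K\ll n\le\log^2K$, and a process which stays in the interior of $V$ with probability tending to one.

Put $\bar\varphi=\int_0^1\varphi\circ\Phi_s\,ds$. By (2.2) and Lemma 4.3, we must show that $n^{-1}\sum_{i<n}\bar\varphi(Y_i)\to\int\varphi\,d\mu_\Lambda$ in probability, where $Y_0=X_0+U_0/K$. The chain is obtained by applying the random maps
$$f_i=f+K^{-1/2}\Sigma^{1/2}Z_i.$$
They are independent of $Y_0$, and $\max_{i\le n}\|f_i-f\|_{C^1}\to0$ in probability.

Suppose that the convergence fails. Along a subsequence we can then fix the maps, still tending to $f$, and find sets $A_K$ of volume at least $cK^{-d}=e^{-o(n)}$ whose orbits stay in $V$ and have averages bounded away from $\int\varphi\,d\mu_\Lambda$. By compactness and a diagonal argument, we can shrink $A_K$, keeping its volume $e^{-o(n)}$, so that the empirical measures of these orbits converge uniformly to one measure $\eta$. This measure is $f$-invariant, hence carried by $\Lambda$, and
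$$\int\bar\varphi\,d\eta\ne\int\varphi\,d\mu_\Lambda.\tag{6.1}$$

Take a finite partition of $V$ into small cells with $\eta$-null boundaries. For each $q$, the frequencies of the words of length $q$ in the itineraries of points of $A_K$ converge to their $\eta$-probabilities. Counting words with given frequencies and letting $q\to\infty$, we see that $A_K$ has at most $e^{nh(\eta)+o(n)}$ itineraries of length $n+1$.

Fix one itinerary, and an affine space $P$ parallel to $G$ at a point of its first cell. Let $y,y'\in P$ follow this itinerary. If $V$ and the cells are small, domination and the mean value theorem show by induction that $y_i-y_i'\in\mathcal C(y_i)$ for all $i\le n$. The tangent spaces to the images of $P$ also stay in the cones.

Project along $E$ onto $G$, both taken at a point of the last cell. By the cone property, this projection is injective on the images of such points, and its Jacobian is bounded below. The change of variables formula gives
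$$\int\big|\det D(f_n\circ\dots\circ f_1)|_P\big|\le C,$$
where the integral is over the points of $P$ with the given itinerary.

Orbits from $A_K$ spend all but $o(n)$ of their time arbitrarily near $\Lambda$. During such stretches, domination brings the tangent spaces arbitrarily near $G$. So, uniformly on $A_K$, the integrand is $\exp(n\int\psi\,d\eta+o(n))$. Integrating over $P$ and summing over itineraries, we find
$$e^{-o(n)}\le\operatorname{vol}(A_K)\le\exp\Big(n\,h(\eta)-n\int\psi\,d\eta+o(n)\Big).$$
Thus $h(\eta)\ge\int\psi\,d\eta$.

The flow-invariant measure $\int_0^1(\Phi_s)_*\eta\,ds$ has the same entropy as $\eta$ and the same exponents along $G$. By (H4) it equals $\mu_\Lambda$, which contradicts (6.1). This proves (i).

### 6.2 The qsd

For $\varphi\ge0$ and $t=\log^2K$, (2.1) gives
$$\int\varphi\,d\mathfrak m_K\ge\mathbb E_{\mathfrak m_K}\Big[\frac1t\int_0^t\varphi(X_s)\,ds\ ;\ X_0\in V,\ T>t\Big].$$
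By (i), every limit point satisfies $\mu\ge\mu(\Lambda)\mu_\Lambda$. Both sides give $\Lambda$ the same mass, so they agree on $\Lambda$. If the basin is dense, then $\mu(\Lambda)=1$ by Lemma 4.2.

### 6.3 Singular hyperbolic attractors

Let $\eta$ be an ergodic probability measure on such an attractor. Area expansion gives $\int\psi\,d\eta>0$. If $\eta$ sits on an equilibrium, its entropy is zero. Otherwise its exponents along $G$ are $0$ and $\int\psi\,d\eta$, and the third is negative.

By (P2), in all cases $h(\eta)\le\int\psi\,d\eta$, with equality only if $\eta$ is SRB. In that case $\eta$ is physical by (P3), so $\eta=\mu_\Lambda$. The ergodic decomposition now gives (H4). ∎

## 7 Proof of Theorem 3.3

### 7.1 Properties of the Ricker map

Let $a$ be chaotic, and let $\mathcal T$ be the transfer operator of $g$ acting on densities. We use the following classical properties of Collet–Eckmann maps with negative Schwarzian derivative.

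- **(R1)** The support $\Lambda$ of $\rho$ is a cycle of $q$ intervals, with endpoints $g^j(1)$, $1\le j\le2q$, and it contains $1$. Every interval in $(0,\infty)$ has an image containing $1$ [MS].
- **(R2)** The density $\rho$ is bounded below on $\Lambda$ [Ke], and belongs to $L^p$ for all $p<2$ [NS].
- **(R3)** There is $\theta<1$ such that every probability density $\varphi$ of bounded variation on $\Lambda$ satisfies [KN, Yo]
$$\Big\|\frac1q\sum_{j<q}\mathcal T^{n+j}\varphi-\rho\Big\|_1\le C\theta^n\|\varphi\|_{BV}.$$

As the critical orbit is infinite, the $q$ intervals are disjoint, and the points $1$ and $g^j(1)$, $j>2q$, are interior to $\Lambda$. Hence $g^{2q}(V)\subset\Lambda$ for a compact neighborhood $V$ of $\Lambda$, and $\Lambda$ is an attractor with dense basin.

Lemma 4.1 and (4.1) hold for the Ricker chain, with the same proofs. If $g(x)$ is small, the chain dies at the next step with probability $e^{-Kg(x)}\ge e^{-cK/2}$. Otherwise $g(x)$ lies in a fixed compact set, and Stirling's formula gives (2.3). So (4.1) applies to the whole state space, and
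$$\lambda_0+\mathfrak m_K(V^c)\le e^{-cK}.\tag{7.1}$$

**Lemma 7.1.** *There are $A>0$ and intervals $J_1,\dots,J_q$, one in each component of $\Lambda$, with the following property. If $I\subset V$ is an interval of length $\ell\le1/2$ and $n\ge A\log(1/\ell)$, then $g^n(I)$ lies in a component of $\Lambda$ and contains the corresponding $J_i$.*

*Proof.* Since $g^{2q}$ is analytic and nonconstant, $g^{2q}(I)$ is an interval in $\Lambda$ of length at least $c\ell^C$. Apply (R3) to its normalized indicator. For $A$ large, the interval $g^n(I)$ carries more than three quarters of the $\rho$-mass of its component. Take for $J_i$ the middle third of the component, measured with $\rho$. ∎

### 7.2 A minorization

Put $\sigma=K^{-1/2}$ and
$$Q(x,\cdot)=\mathcal N\big(g(x),\sigma^2v(x)\big),\qquad v=g.$$
Outside a large compact interval in $(0,\infty)$, we modify $g$ and $v$ so that they are smooth and bounded on $\mathbb R$, with bounded derivatives and $\inf v>0$. Let $L=2+\sup|g'|$. The *defect* of a probability measure $\eta$ is
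$$\|\eta Q-\eta\|_{\rm TV}+\eta(V^c).$$

**Proposition 7.2.** *For every $\varepsilon>0$ and all large $K$, two probability measures with defect at most $\kappa$ are within $K^\varepsilon\kappa$ of each other in total variation.*

The difficulty is that folding at the critical point might keep the law of the chain confined to intervals of length about $\sigma$. To exclude this, we stop at the first time when some bounded realization of the noise gives a large derivative. Smoothness then forces a substantial set of realizations to do the same.

*Proof.* Let $\varepsilon$ be small, and put
$$\tau=\Big\lfloor\frac{\varepsilon\log(1/\sigma)}{3\log L}\Big\rfloor,\qquad M=L^{3\tau}\asymp\sigma^{-\varepsilon}.$$
In this proof, multiplicative constants may depend on $\varepsilon$.

*Step 1: blocks of $\tau$ steps.* Set
$$S(x)^2=\sum_{i=1}^\tau v(g^{i-1}x)\,\big((g^{\tau-i})'(g^ix)\big)^2.$$
Couple the chain step by step with its linearization along the orbit of $x$, as in Lemma 4.3. Outside a negligible event, the deviations from that orbit are at most $C\sigma L^\tau\log K$. Each step then costs at most $C\sigma L^{2\tau}\log^2K$. Thus
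$$\big\|Q^\tau(x,\cdot)-\mathcal N\big(g^\tau x,\sigma^2S(x)^2\big)\big\|_{\rm TV}\le\sigma^{1/2}.\tag{7.2}$$

The chain rule gives $|D^jg^\tau|\le C_jL^{j\tau}$ and $|D^j(S^2)|\le C_jL^{(j+2)\tau}$. Since $c\le S\le CL^\tau$, it follows that $|D^jS|\le C_jM^j$ for $j\ge1$. In the variable $\xi=Mx$, the Gaussian block is
$$\Psi(\xi,z)=Mg^\tau(\xi/M)+\sigma MS(\xi/M)\,z,$$
with $z$ standard normal. For $|z|\le1$, all derivatives of $\Psi$ of order $j\ge1$ are bounded by $C_jM$.

*Step 2: a first time of expansion.* Fix $x\in V$, and an integer $m$, independent of $K$, such that $(m-1)\tau\ge2A\log(1/\sigma)$. On the cube $[-1,1]^m$, define
$$\xi_0=Mx,\qquad\xi_k=\Psi(\xi_{k-1},z_k),\qquad\Gamma_k=\sup\|\nabla\xi_k\|.$$
By induction, $\xi_k/M$ is within $C\sigma M$ of $\Lambda$ for $k\ge1$.

Let $z_1$ vary while the other variables are zero. By Lemma 7.1, $\xi_m/M$ covers one of the $J_i$, so $\Gamma_m>1$. Let $k$ be the first index with $\Gamma_k>1$.

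Put $r=m^2+1$. We use the interpolation inequality on the cube: if $\|Du\|_\infty\le\alpha$ and $\|D^ru\|_\infty\le\alpha H$ with $H\ge1$, then
$$\|D^ju\|_\infty\le C\alpha H^{(j-1)/(r-1)}\qquad(1\le j\le r).$$

We claim that $\|D^r\xi_i\|_\infty\le CM^i$ for $i\le k$. Indeed, $u=(\xi_{i-1},z_i)$ has a bounded first derivative, by the choice of $k$. Each term of Faà di Bruno's formula for $D^r(\Psi\circ u)$ is bounded by $CM\prod_l\|D^{j_l}u\|_\infty$ with $\sum_lj_l=r$. By induction and interpolation, the product is at most $CM^{i-1}$. This proves the claim.

Interpolating once more, we obtain
$$\|D^2\xi_k\|_\infty\le C\,\Gamma_kM^{1/m}.$$
So there is a subcube of side $cM^{-1/m}$ on which one partial derivative of $\xi_k$ has modulus between $c\Gamma_k$ and $\Gamma_k$. Its Gaussian measure is at least $c/M$. Integrate first in the corresponding variable. The law of $\xi_k/M$ then dominates a mixture, of total mass $c/M$, of uniform laws on subintervals of $V$ of length $cM^{-2}$.

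*Step 3: reaching a fixed interval.* For each such interval $I$, Lemma 7.1 gives $n\le3A\log M$ with $g^n(I)\supset J_1$. Represent $Q$ by the random maps $g+\sigma\sqrt v\,Z$, and restrict to $|Z|\le\log K$, which has probability tending to one.

The composition of $n$ such maps is $L^n$-Lipschitz. It is within $C\sigma L^n\log K$ of $g^n$, and this tends to $0$ when $\varepsilon$ is small. Hence it maps $I$ over the middle half $J$ of $J_1$, and the image of the uniform law on $I$ dominates $L^{-n}\mathrm{Leb}_J$.

*Step 4: conclusion.* Let $N=\lceil\log^2K\rceil$ and $\bar Q=N^{-1}\sum_{n=1}^NQ^n$. By the preceding steps, for every $x\in V$ the measure $\bar Q(x,\cdot)$ dominates $\sigma^{C_0\varepsilon}\mathrm{Leb}_J$, up to an error of mass $m\sigma^{1/2}$ coming from (7.2). Here $C_0=2+3A\log L$ does not depend on $\varepsilon$. For small $\varepsilon$, it follows that
$$\|\bar Q(x,\cdot)-\bar Q(x',\cdot)\|_{\rm TV}\le1-c\sigma^{C_0\varepsilon}\qquad(x,x'\in V).$$
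If $\eta$ and $\eta'$ have defect at most $\kappa$, we deduce
$$\|\eta-\eta'\|_{\rm TV}\le CN\kappa+\big(1-c\sigma^{C_0\varepsilon}\big)\|\eta-\eta'\|_{\rm TV}.$$
Since $\varepsilon$ is arbitrarily small, the proposition follows. ∎

### 7.3 Proof of the upper bound

Spread each atom of $\mathfrak m_K$ uniformly over its cell $[n/K,(n+1)/K)$, and call the result $\widetilde{\mathfrak m}_K$. By the Poisson local limit theorem, the transition law from $x\in V$, spread in the same way, is within $C\sigma$ of $Q(y,\cdot)$ for every $y$ in the cell of $x$. With (7.1), this shows that $\widetilde{\mathfrak m}_K$ has defect $O(\sigma)$.

We now estimate the defect of $\rho$. Since $\rho$ is invariant, $\rho Q=\rho\mathcal R$, where $\mathcal R(y,\cdot)=\mathcal N(y,\sigma^2y)$. For $\varphi$ of bounded variation on $\Lambda$,
$$\|\varphi\mathcal R-\varphi\|_1\le C\sigma\|\varphi\|_{BV}.$$

Let $\varphi_n$ be the average in (R3), started from the uniform density on $\Lambda$. Choose $n=O(\log K)$ with $\|\varphi_n-\rho\|_1\le\sigma$.

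By the negative Schwarzian derivative, each inverse branch $\beta$ of an iterate of $g$ has $|\beta'|^{-1/2}$ concave, hence $|\beta'|$ convex. The domains of the branches involved end at points $g^j(1)$ with $j\le n+3q$. So $\varphi_n$ is convex on each interval of a partition of $\Lambda$ into $O(n)$ intervals. The function $\varphi=\min(\varphi_n,\sigma^{-1/2})$ therefore satisfies
$$\|\varphi\|_{BV}\le Cn\,\sigma^{-1/2}.$$
By (R2), for every $p\in(1,2)$,
$$\|\rho-\varphi\|_1\le\sigma+\int(\rho-\sigma^{-1/2})^+\le C_p\,\sigma^{(p-1)/2}.$$
Consequently the defect of $\rho$ is at most
$$2\|\rho-\varphi\|_1+C\sigma\|\varphi\|_{BV}\le\sigma^{1/2-o(1)}.$$

Proposition 7.2 gives $\|\widetilde{\mathfrak m}_K-\rho\|_{\rm TV}\le K^{-1/4+o(1)}$. Passing to cells yields the upper bound.

For the last assertion of the theorem, start from $x\in V$ and let $t=\lceil K^\varepsilon\rceil$. By Lemma 4.1 and the local limit estimate above, the averaged law, spread over cells, has defect $O(1/t+\sigma)$. Compare it with $\widetilde{\mathfrak m}_K$ by Proposition 7.2, using an exponent smaller than $\min(\varepsilon,1/2)$.

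### 7.4 Proof of the lower bound

Let $d_K=\|\mathfrak m_K-\rho_K\|_{\rm TV}$. By (R2),
$$\mathfrak m_K\big(|x-1|\le\sqrt\sigma\big)\ge c\sqrt\sigma-d_K.$$
For such $x$ we have $g(x)\ge g(1)-C\sigma$. By the central limit theorem, the next state exceeds $g(1)$ with probability at least some $c'>0$. On the other hand, $\rho_K$ vanishes above $g(1)=\max g$. Quasi-stationarity gives
$$d_K\ge\mathfrak m_K\big(x>g(1)\big)\ge c'\big(c\sqrt\sigma-d_K\big).$$
Hence $d_K\ge c''\sqrt\sigma=c''K^{-1/4}$. ∎
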